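\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newcommand{\E}{\mathbb E}
\newcommand{\sO}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Classical estimation of out-of-time-order correlators\\
  of random circuits in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\renewcommand{\thefootnote}{}
\footnotetext{\emph{AMS 2020 subject classification.} 81P68 (Primary),
  68Q12, 68W20, 60B15, 60J10 (Secondary).}
\footnotetext{\emph{Keywords and phrases.} Out-of-time-order correlator,
  random quantum circuit, classical simulation, Efron--Stein
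  decomposition, quantum advantage}}

\begin{abstract}
\noindent
An \emph{out-of-time-order correlator} (OTOC) measures how far a local
perturbation has spread through a quantum circuit. Estimating it for a
given random circuit has been proposed as a source of verifiable quantum
advantage. Efficient classical algorithms were recently found in one
dimension \citep{Lewis2026,Liu2026}, leaving higher dimensions open. We
show that the first-order (four-point) OTOC of a circuit of Haar random
two-qubit gates can be estimated classically, with inverse-polynomial
mean squared error, in quasi-polynomial time. This holds in every
dimension, and more generally for every layout that is connected over
windows of bounded depth. The depth may be any polynomial, and the
initial state may be any state with known Pauli expectations. The proof
shows that the OTOC is close to a sum of functions of polylogarithmically
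many gates each. For OTOCs of higher order we obtain a weaker
approximation, which gives non-uniform quasi-polynomial algorithms at
fixed accuracy.
\end{abstract}

\section{Introduction}
\emph{Out-of-time-order correlators} (OTOCs) go back to
\citet{Larkin1969}. A quantum system is run forward in time, perturbed
locally and run backward, and one asks whether the perturbation is
visible at a distant site. Repeating the echo $k$ times gives the
correlator OTOC$^{(k)}$ of order $k$. In experiments with random circuits
these quantities remain sensitive to the individual circuit at depths
where ordinary expectation values have decayed
\citep{Mi2021,Google2025}. They are therefore candidates for a quantum
advantage that can be checked on a second device. \citet{King2025} have
turned their estimation into an asymptotic problem, posed for Haar random
gates on a two-dimensional grid and for inverse-polynomial accuracy.

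The average of OTOC$^{(1)}$ over all circuits is governed by a classical
Markov chain on Pauli strings \citep{Nahum2018,Keyserlingk2018}. The
difficulty lies in the deviation of a single circuit from this average.
For ordinary expectation values, \citet{Angrisani2024} give a
quasi-polynomial algorithm in every geometry. Their analysis needs
independent layers, whereas an echo uses each gate several times. For
OTOCs, Monte Carlo and related heuristics can work well in practice; see
\citet{Google2025}, \citet{Suchsland2026} and the preprints
\citet{Core2026} and \citet{Scrambling2026}. On the other hand,
\citet{Bermejo2026} find that tensor networks with belief propagation
cannot feasibly reproduce the two-dimensional experiment.

The closest earlier results concern one dimension. \citet{Mele2026} prove
an error bound for an estimator of the endpoint OTOC$^{(1)}$ which keeps
the gates in a region of space-time and averages over the others.
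\citet{Lewis2026} give a provably efficient algorithm for OTOC$^{(1)}$ in
brickwork circuits on a chain. \citet{Liu2026} develop a polynomial-time
algorithm for OTOC$^{(1)}$ and OTOC$^{(2)}$ in typical one-dimensional
circuits. They name the extension to higher dimensions, and the status of
quantum advantage in two dimensions, as open problems.

Here we answer these questions for OTOC$^{(1)}$, up to the difference
between polynomial and quasi-polynomial time. For $n$ qubits, depth $d$
and root mean squared error $\varepsilon$, we give a classical algorithm
with running time $\exp(\mathrm{polylog}(nd/\varepsilon))$ in every fixed
dimension. Thus no choice of polynomial depth and inverse-polynomial
accuracy gives an advantage of order $\exp(n^c)$ with $c>0$. As in the
low-degree method of \citet{Linial1993}, the algorithm rests on a
structural fact: the correlator is nearly a function of low degree in the
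gates. The proof uses integration by parts on the group of gates and
second moments of the circuit. It needs no description of the operator
front. For $k\geq 2$ we prove a weaker statement, and the complexity of
OTOC$^{(2)}$ at general inverse-polynomial accuracy remains open.

Section \ref{S:model} sets up the circuits, the correlators and the
computational problem. Section \ref{S:results} contains the low-degree
approximation, the algorithm derived from it and the results for higher
orders. The remaining proofs occupy Sections
\ref{S:spread}--\ref{S:higher}.

\section{The model}
\label{S:model}
We define the correlators in Section \ref{sub:circ} and the expansion
used to approximate them in Section \ref{sub:ES}. Section
\ref{sub:context} specifies what is meant by estimating them.

\subsection{Circuits and correlators}
\label{sub:circ}
Take $n\geq2$ qubits and let $\tau:=2^{-n}\tr$. The $2^n\times2^n$
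matrices form a Hilbert space $\mathcal H$ with inner product $\langle
A,A'\rangle:=\tau(A^\dagger A')$ and norm $\|\cdot\|_\tau$. The set
$\mathcal P:=\{I,X,Y,Z\}^{\otimes n}$ of Pauli strings is an orthonormal
basis. For $P\in\mathcal P$, $\supp P$ is the set of qubits where $P$ is
not the identity. Operator norms are denoted by $\|\cdot\|$.

A \emph{layout} of depth $d$ is a sequence of $d$ matchings on
$\{1,\dots,n\}$, called layers. We assume throughout that $d\geq w$ and
that the layout is \emph{$w$-connected}: the union of any $w$ consecutive
layers is a connected graph on all qubits. The brickwork layout on a
$\nu$-dimensional grid, which cycles through the even and odd edges in
each coordinate direction, is $2\nu$-connected.

Each edge of each layer is a gate, and $\mathcal G$ is the set of gates.
The gates $a\in\mathcal G$ carry independent Haar distributed matrices
$g_a\in SU(4)$. Let $U_t$ be the product of these matrices in layer $t$
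and let $U:=U_d\cdots U_1$. Fix a Pauli string $B$ and a single-qubit
Pauli matrix $M$ on qubit $1$. For a density matrix $\rho$ that does not
depend on the gates, the OTOC of order $k$ is
\begin{align}\label{eq:otoc}
  F^{(k)}_\rho:=\tr\big(\rho\,(bM)^{2k}\big),\qquad\text{where }
  b:=U^\dagger BU.
\end{align}
The problems of \citet{King2025} are the case $\nu=2$,
$\rho=|0^n\rangle\langle0^n|$. The choice $\rho=2^{-n}I$ is referred to
as infinite temperature.

Logarithms are to base $2$, and $C$ is a sufficiently large absolute
constant. For an accuracy $0<\varepsilon\leq\frac12$ we abbreviate
$$N:=8nd,\qquad \ell:=\log(N/\varepsilon).$$

\subsection{Expansion in the gates}
\label{sub:ES}
For a function $F$ of the gates let $\|F\|_2^2:=\E|F|^2$, and write
$g_T:=(g_a)_{a\in T}$. The decomposition of \citet{Efron1981} is the
orthogonal sum
\begin{align}\label{eq:ES}
  F=\sum_{S\subseteq\mathcal G}F_S,\qquad
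  F_S:=\sum_{T\subseteq S}(-1)^{|S\setminus T|}\,\E[F\mid g_T].
\end{align}
Here $F_S$ is the projection of $F$ onto the space $\mathcal L_S$ of
functions that depend only on $g_S$ and have mean zero in each $g_a$,
$a\in S$. The truncation at degree $D$ and the mass of a family $\mathcal
S$ of sets of gates are
$$F^{\leq D}:=\sum_{|S|\leq D}F_S,\qquad
  \mu_F(\mathcal S):=\sum_{S\in\mathcal S}\|F_S\|_2^2.$$
In particular, $\|F-F^{\leq D}\|_2^2=\mu_F\{S:|S|>D\}$.

\subsection{Computational context}
\label{sub:context}
An algorithm receives the layout, the matrices $g_a$, the operators $B$
and $M$, and $\varepsilon$. It may ask for any of the numbers $\tr(\rho
P)$, $P\in\mathcal P$. For product states and stabilizer states these
take polynomial time to compute. We count arithmetic operations and such
queries. As in \citet{Lewis2026}, the output $\widehat F$ has to satisfy
\begin{align}\label{eq:task}
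  \E\big|\widehat F-F^{(k)}_\rho\big|^2\leq\varepsilon^2,
\end{align}
where we average over the gates and the randomness of the algorithm. By
Markov's inequality the error then exceeds $\varepsilon/\sqrt\delta$ with
probability at most $\delta$.

A quantum computer that can prepare $\rho$ achieves \eqref{eq:task} with
$\sO(knd/\varepsilon^2)$ gates. On a grid, the interesting depths are
those at which $b$ begins to overlap with $M$. There the fluctuations
between circuits are observed to decay only polynomially
\citep{Google2025}, so the ensemble average is not an adequate answer for
$\varepsilon=1/\mathrm{poly}(n)$. Our results are asymptotic and involve
large constants. They say nothing about the cost of reproducing existing
experiments, which also use other gate distributions.

\section{Results}
\label{S:results}
Section \ref{sub:spread} records the mixing estimate on which our
arguments rely. The main approximation follows in Section
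\ref{sub:low} and the algorithm in Section \ref{sub:alg}.

\subsection{Spreading of Pauli strings}
\label{sub:spread}
After a short stretch of the circuit, a Pauli string is nearly orthogonal
to any matrix chosen in advance.

\begin{proposition}\label{P1}
  Let $W$ be the product of $qw$ consecutive layers and let
  $P\in\mathcal P\setminus\{I\}$. If $A$ is a random matrix which is
  independent of $WPW^\dagger$ and satisfies $\|A\|_\tau\leq1$, then
  \begin{align}\label{eq:P1}
    \E\big|\tau(WPW^\dagger A)\big|^2\leq
    \frac1{4^n-1}+\Big(\frac45\Big)^q.
  \end{align}
\end{proposition}

\begin{remark}\label{R1}\mbox{}
\begin{enumerate}
\item For an integer $K\geq1$ put
  \begin{align}\label{eq:sK}
    s_K:=w\lceil12K\log N\rceil.
  \end{align}
  If $n\geq2K\log N$ and $W$ has $s_K$ layers, the right hand side of
  \eqref{eq:P1} is at most $2N^{-4K}+N^{-3K}\leq N^{-2K}$. We will use
  the proposition only in this form.
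\item The ingredients are known. They are the Markov chain on Pauli
  strings (see \citealt{Harrow2009}) and the observation of
  \citet{Dalzell2022} that connectivity forces steps of an associated
  random walk. Windows of connected layers also appear in
  \citet{Belkin2023}. Section \ref{S:spread} gives a short proof.
\end{enumerate}
\end{remark}

\subsection{The low-degree approximation}
\label{sub:low}
At infinite temperature, $F^{(1)}_\rho=\langle b,MbM\rangle$ is a bounded
quadratic form in the unit vector $b$. We approximate all such forms at
once.

\begin{theorem}\label{T1}\mbox{}
\begin{enumerate}
\item Let $\chi:\mathcal H\to\mathcal H$ be a deterministic linear map
  with $\|\chi\|\leq1$, and let $F:=\langle b,\chi b\rangle$. For every
  integer $K\geq1$ with $n\geq2K\log N$,
  \begin{align}\label{eq:T1a}
    \|F-F^{\leq D}\|_2^2\leq4d\,2^{-K}\qquad\text{if }D\geq CwK^3\log N.
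  \end{align}
\item Let $F:=F^{(1)}_\rho$ for an arbitrary state $\rho$. Then
  \begin{align}\label{eq:T1b}
    \|F-F^{\leq D}\|_2\leq\varepsilon\qquad
    \text{if }n\geq C\ell^3\text{ and }D\geq Cw\ell^7.
  \end{align}
  At infinite temperature it suffices that $n\geq C\ell^2$ and $D\geq
  Cw\ell^4$.
\end{enumerate}
\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item The mechanism is as follows. Perturbations of the circuit at well
  separated times move $b$ in nearly orthogonal directions, and the same
  holds for mixed derivatives. If $F$ is tested against a function of
  high degree, each integration by parts therefore gains a small factor,
  as long as all derivatives fall on the same copy of $b$. The product
  rule spreads them over both copies. However, since there are only two
  copies, a derivative on one of them can be traded for a derivative on
  the other.
\item Part 1 also covers the probability $\sum_{P\in\mathcal
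    E}\tau(Pb)^2$ of any event $\mathcal E\subseteq\mathcal P$ under the
  Pauli distribution of $b$, for instance an event about operator size.
\item Some lower bound on $n$ is needed. For $n=2$ the matrix $U$ is Haar
  distributed given any proper subset of the gates, so that all the
  variance of $F$ sits on $S=\mathcal G$.
\item We prove Theorem \ref{T1} in Section \ref{S:T1}, using the lemmata
  of Section \ref{S:key}.
\end{enumerate}
\end{remark}

\subsection{Application: Estimating the correlator}
\label{sub:alg}
The conditional expectations in \eqref{eq:ES} can be sampled cheaply when
$T$ is small. This turns Theorem \ref{T1} into an algorithm.

\begin{theorem}\label{T2}
  There is a randomized classical algorithm which, for every
  $w$-connected layout, every state $\rho$ and every
  $0<\varepsilon\leq\frac12$, returns $\widehat F$ with $\E|\widehat
  F-F^{(1)}_\rho|^2\leq\varepsilon^2$ in
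  $$\exp\Big(\sO\Big(w\log^8\frac{nd}\varepsilon\Big)\Big)$$
  operations. At infinite temperature the exponent $8$ can be replaced by
  $5$.
\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item With $w=4$, the OTOC$^{(1)}$ problem of \citet{King2025} is solved
  in quasi-polynomial time at every polynomial depth, with
  inverse-polynomial error and failure probability. On a chain, our bound
  does not improve on \citet{Lewis2026}.
\item Keeping some gates and averaging over the rest is also the basis of
  the estimator of \citet{Mele2026}. We use a signed sum over all small
  sets of kept gates in place of a single region. Expansions of OTOCs in
  circuits with few non-Clifford gates were used by \citet{Mi2021}.
\end{enumerate}
\end{remark}

\begin{proof}[Proof of Theorem \ref{T2}]
  Let $F:=F^{(1)}_\rho$ and apply Theorem \ref{T1}.2 with accuracy
  $\varepsilon/2$. If its condition on $n$ fails, we compute $F$ by
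  matrix multiplication in $2^{\sO(n)}d$ operations, which is within the
  stated bound. Otherwise $\|F-F^{\leq D}\|_2\leq\varepsilon/2$ for an
  integer $D=\sO(w\ell^7)$, or $D=\sO(w\ell^4)$ at infinite temperature.
  By \eqref{eq:ES}, $F^{\leq D}$ is a signed sum of at most $(2|\mathcal
  G|+1)^D\leq N^D$ terms $\E[F\mid g_T]$ with $|T|\leq D$.

  Fix such a $T$. For each gate $a$, the function $F$ is a polynomial
  which is homogeneous of degree two in $g_a$ and of degree two in
  $\overline{g_a}$. The two-qubit Clifford group is a unitary $2$-design
  \citep{Dankert2009}, that is, it has the same averages of such
  polynomials as Haar measure. Keep the given matrices on $T$ and put
  independent uniform Clifford matrices on all other gates. The OTOC of
  the new circuit has modulus at most $1$ and mean $\E[F\mid g_T]$.

  A Clifford gate maps a Pauli string to a signed Pauli string, and a
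  gate in $T$ maps it to a combination of at most $15$ strings. Hence in
  the new circuit $b$ is a combination of at most $15^D$ strings, and
  $(bM)^2$ of at most $15^{2D}$. One sample thus costs
  $15^{2D}\mathrm{poly}(N)$ operations.

  Averaging $\lceil4N^{2D}/\varepsilon^2\rceil$ samples estimates each
  term with root mean squared error at most $\varepsilon N^{-D}/2$. By
  the triangle inequality the total error is at most $\varepsilon$. The
  cost is $N^{\sO(D)}\varepsilon^{-2}$.
\end{proof}

\subsection{Higher orders}
\label{sub:higher}
For $k\geq2$ the correlator contains more than two copies of $b$, and the
trading of derivatives is no longer available. First derivatives can
still be controlled.

\begin{theorem}\label{T3}\mbox{}
\begin{enumerate}
\item Let $n\geq2\log N$ and $F:=\tau(A(bM)^{2k})$, where $A$ is
  deterministic and $\|A\|\leq1$. Then
  \begin{align}\label{eq:T3}
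    \sum_{S}|S|\,\|F_S\|_2^2\leq Ck^2w\log N.
  \end{align}
  In particular, $\|F-F^{\leq D}\|_2\leq\varepsilon$ if $D\geq
  Ck^2w\varepsilon^{-2}\log N$.
\item For all $k,\nu,\varepsilon$ there is $c=c(k,\nu,\varepsilon)$ with
  the following property. For the brickwork layout on a $\nu$-dimensional
  grid with $n\geq c\log N$ and for every state $\rho$, the function
  $F:=F^{(k)}_\rho$ satisfies $\|F-F^{\leq D}\|_2\leq\varepsilon$ if
  $D\geq(\log N)^c$.
\end{enumerate}
\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item The truncation $F^{\leq D}$ is a polynomial in the entries of the
  $g_a$ and $\overline{g_a}$ with $(kN)^{\sO(D)}$ monomials. Its
  coefficients do not depend on the circuit instance. Given a table of
  them, OTOC$^{(k)}$ at infinite temperature can be estimated in
  $\exp(\sO(\varepsilon^{-2}\log^2N))$ operations, for fixed $k$ and $w$.
  By part 2, the OTOC$^{(2)}$ problem of \citet{King2025} has a
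  non-uniform quasi-polynomial algorithm at each fixed accuracy.
\item For $k\geq2$ we do not know how to compute this table efficiently.
  Theorem \ref{T3} does not decide the conjecture of \citet{King2025}
  that OTOC$^{(2)}$ has no classical algorithm running in time
  $\mathrm{poly}(n,d,1/\varepsilon)$.
\item Theorem \ref{T3} is proved in Section \ref{S:higher}.
\end{enumerate}
\end{remark}

\section{Proof of Proposition \ref{P1} (Spreading)}
\label{S:spread}
For a two-qubit Pauli matrix $h\neq I$ and a Haar distributed $g$,
$$\E\big[ghg^\dagger\otimes ghg^\dagger\big]
  =\frac1{15}\sum_{h'\neq I}h'\otimes h'.$$
For an edge $e$ let $\Pi_e$ be the following Markov kernel on $\mathcal
P$. If the restriction of the string to $e$ is the identity, nothing
happens. Otherwise this restriction is replaced by a uniform choice among
the $15$ non-identity values. Write $WPW^\dagger=\sum_Qc_QQ$ with real
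$c_Q$. Induction over the gates gives
$\E[c_Qc_{Q'}]=1_{Q=Q'}\,\pi(P,Q)$, where $\pi$ is the product of the
kernels $\Pi_e$ along $W$. Consequently,
\begin{align}\label{eq:second}
  \E\big|\tau(WPW^\dagger A)\big|^2
  =\sum_Q\pi(P,Q)\,\E|\tau(QA)|^2\leq\max_Q\pi(P,Q).
\end{align}

Each $\Pi_e$ is an orthogonal projection on $\ell^2(\mathcal P)$. The
functions
$$f_R(Q):=2^{-|R|}\,1_{\supp Q\subseteq R},\qquad
  R\subseteq\{1,\dots,n\},$$
are a basis of the space $\mathcal V$ of functions of $\supp Q$. If $R$
contains both or neither of the ends of $e$, then $\Pi_ef_R=f_R$. If
$e=\{x,y\}$ with $x\in R$ and $y\notin R$, then
\begin{align}\label{eq:wall}
  \Pi_ef_R=\tfrac25\big(f_{R\setminus\{x\}}+f_{R\cup\{y\}}\big),
\end{align}
because $3$ of the $15$ values are the identity at $y$. Let $\mathcal
V_0$ be the span of $f_\emptyset$ and $f_{\{1,\dots,n\}}$. Every $\Pi_e$
fixes $\mathcal V_0$ pointwise and preserves $\mathcal V_0^\perp$.

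Let $\Pi$ be the product of the kernels in $w$ consecutive layers. Equip
$\mathcal V/\mathcal V_0$ with the $\ell^1$-norm of the coefficients of
the remaining $f_R$. By \eqref{eq:wall} each $\Pi_e$ is a contraction for
this norm. By connectivity, each remaining $f_R$ meets an edge with
exactly one end in $R$, and it is unchanged until the first such edge.
Hence both $\Pi$ and $\Pi^\top$ have norm at most $\frac45$ on $\mathcal
V/\mathcal V_0$.

The range of $\Pi^\top\Pi$ lies in $\mathcal V$. Indeed, $\Pi_e$ makes a
function symmetric in $X,Y,Z$ at both ends of $e$ and preserves such
symmetry elsewhere, and every qubit lies on some edge. An eigenvector of
$\Pi^\top\Pi$ in $\mathcal V_0^\perp$ with non-zero eigenvalue therefore
gives a non-zero eigenvector in $\mathcal V/\mathcal V_0$, and its
eigenvalue is at most $(\frac45)^2$. So $\Pi$ has $\ell^2$-norm at most
$\frac45$ on $\mathcal V_0^\perp$.

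It follows that $\pi$ differs from the orthogonal projection onto
$\mathcal V_0$ by at most $(\frac45)^q$ in operator norm. The entries of
this projection in a row $P\neq I$ are at most $1/(4^n-1)$. With
\eqref{eq:second} we obtain \eqref{eq:P1}.\qed

\section{Key Lemmata}
\label{S:key}
All functions in this section are polynomials in the entries of the gates
and their conjugates. They lie in finite-dimensional translation
invariant spaces, so no questions of domain arise.

A \emph{direction} is a pair $(a,h)$ of a gate $a$ and one of the $15$
Pauli strings $h\neq I$ supported on its two qubits. There are at most
$N$ directions. The derivative
$$\partial_{(a,h)}f:=\frac{d}{dx}f(\dots,e^{ixh}g_a,\dots)\Big|_{x=0}$$
is skew-adjoint in $L^2$, and derivatives at different gates commute. The
operator $\Delta_a:=-\sum_h\partial_{(a,h)}^2$ is the Casimir operator of
$SU(4)$. It commutes with all derivatives and acts as a scalar on the
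matrix coefficients of each irreducible representation. Since $e^{2\pi
  ih}=I$, the operators $i\partial_{(a,h)}$ have integer eigenvalues, so
this scalar is at least $1$ for every non-trivial representation. Thus
$\Delta_a$ preserves $\mathcal L_S$, and
\begin{align}\label{eq:gap}
  \Delta_a\geq1\text{ on }\mathcal L_S\text{ if }a\in S,\qquad
  \Delta_a=0\text{ on }\mathcal L_S\text{ if }a\notin S.
\end{align}

Let $\mathcal I_1,\dots,\mathcal I_K$ be disjoint sets of gates, which we
call \emph{blocks}. For $J\subseteq\{1,\dots,K\}$ let $\mathcal A_J$ be
the set of tuples $\alpha=(\alpha_j)_{j\in J}$ in which $\alpha_j$ is a
direction with its gate in $\mathcal I_j$. Put
$$\partial_\alpha:=\prod_{j\in J}\partial_{\alpha_j},\qquad
  L_j:=\sum_{a\in\mathcal I_j}\Delta_a,\qquad L_J:=\prod_{j\in J}L_j.$$
For a scalar function $\psi$, integration by parts gives
\begin{align}\label{eq:grad}
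  \|\nabla_J\psi\|_2^2:=\sum_{\alpha\in\mathcal A_J}
  \|\partial_\alpha\psi\|_2^2=\E\big[\overline\psi\,L_J\psi\big].
\end{align}
For $H\subseteq J$ let $U[\alpha_H]$ be the circuit in which $g_a$ is
replaced by $hg_a$ for each of the directions $(a,h)=\alpha_j$, $j\in H$.
By the product rule,
\begin{align}\label{eq:leibniz}
  \partial_\alpha b=i^{|J|}\sum_{H\subseteq J}(-1)^{|H|}v^H_\alpha,
  \qquad v^H_\alpha:=U[\alpha_H]^\dagger\,B\,U[\alpha_{J\setminus H}].
\end{align}
We call the blocks \emph{admissible} if, for all $J\neq\emptyset$ and all
$\psi$,
\begin{align}\label{eq:adm}
  \E\Big\|\sum_{\alpha\in\mathcal A_J}\partial_\alpha\psi\;
  \partial_\alpha b\Big\|_\tau\leq4^{|J|}\,\|\nabla_J\psi\|_2.
\end{align}

We need four lemmata. The first derives a tail bound from admissibility.
The next two supply admissible blocks, and the last deals with the
initial state. From now on $\lambda:=2^{16}$.

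\begin{lemma}\label{L:parts}
  Let $F=\langle b,\chi b\rangle$ be as in Theorem \ref{T1}.1. If
  $\mathcal I_1,\dots,\mathcal I_K$ are admissible, then
  $$\mu_F\big\{S:|S\cap\mathcal I_j|\geq\lambda
    \text{ for all }j\big\}\leq8^{-K}.$$
\end{lemma}

\begin{lemma}\label{L:layer}
  Blocks that all lie in the same layer are admissible.
\end{lemma}

\begin{lemma}\label{L:time}
  Let $n\geq2K\log N$ and $s:=s_K$. Let $\mathcal
  T\subseteq\{1,\dots,d-s\}$ be a set whose elements differ by at least
  $s$. Suppose that each of the blocks $\mathcal I_1,\dots,\mathcal I_K$
  is a union of complete layers from $\mathcal T$. Then, for all
  $H\subseteq J$, the Gram matrix $\Gamma$ of
  $(v^H_\alpha)_{\alpha\in\mathcal A_J}$ satisfies
  \begin{align}\label{eq:gram}
    \E\|\Gamma\|\leq2.
  \end{align}
  Moreover, the blocks are admissible.
\end{lemma}

\begin{lemma}\label{L:state}
  Let $\sigma(P):=\supp P\setminus\{1\}$ and, for an integer $r\geq1$,
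  $$\rho_r:=\sum_{P:\,|\sigma(P)|\leq r}\tr(\rho P)\,P.$$
  This sum has at most $4N^r$ terms, and for every $k$,
  \begin{align}\label{eq:state}
    \big\|F^{(k)}_\rho-\tau\big(\rho_r(bM)^{2k}\big)\big\|_2
    \leq3\,(2/3)^{r/2}.
  \end{align}
\end{lemma}

\begin{remark}
  The algebra behind Lemma \ref{L:parts} is a multilinear form of the
  B\'ezout identity $x^mp(1-x)+(1-x)^mp(x)=1$, familiar from
  \citet{Daubechies1988}. Here $x$ and $1-x$ stand for the shares of a
  derivative that fall on the two copies of $b$. Lemma \ref{L:state} is
  the weight truncation argument of \citet{Angrisani2024}, applied once
  at the input of the circuit.
\end{remark}

\begin{proof}[Proof of Lemma \ref{L:parts}]
  Let $\mathcal S$ be the family in the statement and
  $\phi:=\sum_{S\in\mathcal S}\overline{F_S}$, so that $\mu_F(\mathcal
  S)=\|\phi\|_2^2=\E[\phi F]$. By \eqref{eq:gap}, the commuting operators
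  $L_j$ are at least $\lambda$ on $\bigoplus_{S\in\mathcal S}\mathcal
  L_S$. We may therefore set $\psi_J:=L_J^{-1}\phi$ in this space, and
  \eqref{eq:grad} gives
  \begin{align}\label{eq:psi}
    \|\nabla_J\psi_J\|_2\leq\lambda^{-|J|/2}\|\phi\|_2.
  \end{align}
  For disjoint $J,J'\subseteq\{1,\dots,K\}$ define
  $$\Lambda(J,J'):=\sum_{\alpha\in\mathcal A_J}\,
    \sum_{\alpha'\in\mathcal A_{J'}}
    \E\Big[\partial_\alpha\partial_{\alpha'}\psi_{J\cup J'}\cdot
    \big\langle\partial_\alpha b,\chi\,\partial_{\alpha'}b\big\rangle
    \Big].$$
  Then $\Lambda(\emptyset,\emptyset)=\|\phi\|_2^2$. For $j\notin J\cup
  J'$ we have $\psi_{J\cup J'}=L_j\psi_{J\cup J'\cup\{j\}}$. Integrating
  by parts once in the block $\mathcal I_j$ and using the product rule,
  we get
  \begin{align}\label{eq:rec}
    \Lambda(J,J')=\Lambda(J\cup\{j\},J')+\Lambda(J,J'\cup\{j\}).
  \end{align}

  We use \eqref{eq:rec} in two ways. Applying it for $j=1,\dots,K$ gives
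  \begin{align}\label{eq:expand}
    \|\phi\|_2^2=\sum_{J\subseteq\{1,\dots,K\}}\Lambda(J,J^c).
  \end{align}
  Solving it for either term on its right hand side and iterating gives
  \begin{align}\label{eq:trade}
    \Lambda(J,J')=\sum_{H\subseteq J'}(-1)^{|H|}\Lambda(J\cup H,\emptyset)
    =\sum_{H\subseteq J}(-1)^{|H|}\Lambda(\emptyset,J'\cup H).
  \end{align}
  In \eqref{eq:expand}, insert the first form of \eqref{eq:trade} if
  $|J|\geq K/2$ and the second form otherwise. This writes $\|\phi\|_2^2$
  as a signed sum of at most $2^K2^{K/2}$ terms $\Lambda(J,\emptyset)$ or
  $\Lambda(\emptyset,J)$, each with $|J|\geq K/2$.

  Since $\|b\|_\tau=1$ and $\|\chi\|\leq1$, the bounds \eqref{eq:adm} and
  \eqref{eq:psi} imply
  $$|\Lambda(\emptyset,J)|
    =\Big|\E\Big\langle b,\chi\sum_{\alpha\in\mathcal A_J}
    \partial_\alpha\psi_J\,\partial_\alpha b\Big\rangle\Big|
    \leq\Big(\frac4{\sqrt\lambda}\Big)^{|J|}\|\phi\|_2
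    =2^{-6|J|}\|\phi\|_2.$$
  The same bound holds for $\Lambda(J,\emptyset)$, by \eqref{eq:adm} for
  $\overline{\psi_J}$. Hence
  $\|\phi\|_2^2\leq2^{3K/2}2^{-3K}\|\phi\|_2$, that is,
  $\|\phi\|_2^2\leq8^{-K}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:layer}]
  Let the blocks lie in layer $t$, and condition on all other layers.
  Then
  $$B_t:=(U_d\cdots U_{t+1})^\dagger B\,(U_d\cdots U_{t+1})$$
  is a fixed unitary. We work in $L^2\otimes\mathcal H$, where $L^2$
  refers to the gates of layer $t$. Let $\mathsf L_h$ and $\mathsf R_h$
  be left and right multiplication by $h$ on $\mathcal H$, and set
  $$\omega_a:=\sum_hi\partial_{(a,h)}\otimes\mathsf L_h,\qquad
    \Omega_j:=\sum_{a\in\mathcal I_j}\omega_a.$$
  Define $\omega_a'$ and $\Omega_j'$ in the same way with $\mathsf R_h$.
  These operators are self-adjoint. Those belonging to different gates
  commute, because the gates of one layer act on disjoint qubits. With
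  $\Psi:=\psi\otimes B_t$, equation \eqref{eq:leibniz} shows that
  $\sum_\alpha\partial_\alpha\psi\,\partial_\alpha b$ is the pointwise
  conjugate, by $U_t\cdots U_1$, of
  \begin{align}\label{eq:Omega}
    \prod_{j\in J}(\Omega_j'-\Omega_j)\,\Psi.
  \end{align}
  Conjugation preserves $\|\cdot\|_\tau$, so it remains to bound the norm
  of \eqref{eq:Omega}.

  For an operator $\Theta$ on $L^2\otimes\mathcal H$, define the operator
  $[\Theta]$ on $L^2$ by $\langle f',[\Theta]f\rangle:=\langle f'\otimes
  B_t,\Theta(f\otimes B_t)\rangle$. This map preserves order. Since $B_t$
  is unitary, $\langle B_t,AB_t\rangle=\tau(A)$ for every $A$. As $\tau$
  factorizes over disjoint sets of qubits,
  $$\Big[\prod_a\omega_a^{p_a}\Big]=\prod_a[\omega_a^{p_a}],\qquad
    [\omega_a]=0,\qquad[\omega_a^2]=\Delta_a.$$
  The Cauchy--Schwarz inequality gives
  $\omega_a^2\leq15\,\Delta_a\otimes1$. Since $\Delta_a\otimes1$ commutes
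  with $\omega_a$, it follows that $[\omega_a^4]\leq15\Delta_a^2$.
  Therefore
  $$0\leq[\Omega_j^4]=\sum_{a\in\mathcal I_j}[\omega_a^4]
    +3\sum_{\substack{a,a'\in\mathcal I_j\\a\neq a'}}\Delta_a\Delta_{a'}
    \leq15L_j^2.$$
  The same argument applies to $\Omega_j'$, because also $\langle
  B_t,B_tA\rangle=\tau(A)$.

  Fix $H\subseteq J$ and put $\Omega:=\prod_{j\in H}\Omega_j$ and
  $\Omega':=\prod_{j\in J\setminus H}\Omega_j'$. Different blocks involve
  different tensor factors of $L^2$, so
  $[\Omega^4]\leq15^{|H|}L_H^2$ and $[\Omega'^4]\leq15^{|J\setminus
    H|}L_{J\setminus H}^2$. Suppose first that $\psi$ is a joint
  eigenfunction of the $L_j$. Since $\Omega$ and $\Omega'$ commute,
  $$\|\Omega\Omega'\Psi\|^2=\langle\Omega^2\Psi,\Omega'^2\Psi\rangle
    \leq\langle\psi,[\Omega^4]\psi\rangle^{1/2}
    \langle\psi,[\Omega'^4]\psi\rangle^{1/2}
    \leq15^{|J|/2}\langle\psi,L_J\psi\rangle.$$
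  The operator $\Omega\Omega'$ commutes with every $L_j\otimes1$, so
  different joint eigenspaces have orthogonal images. The resulting bound
  thus holds for all $\psi$.

  The expression \eqref{eq:Omega} is a signed sum of $2^{|J|}$ terms
  $\Omega\Omega'\Psi$, and $15^{1/4}<2$. Its squared norm is therefore at
  most $16^{|J|}\langle\psi,L_J\psi\rangle$. Averaging over the other
  layers and using \eqref{eq:grad} and Jensen's inequality, we arrive at
  \eqref{eq:adm}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:time}]
  Fix $H\subseteq J$. A tuple $\alpha\in\mathcal A_J$ has at most one
  direction in each layer. If it has the direction $\alpha_j=(a,h)$ in
  layer $t$, put $(P_t,Q_t):=(h,I)$ for $j\in H$ and $(P_t,Q_t):=(I,h)$
  for $j\notin H$. In all other layers put $(P_t,Q_t):=(I,I)$. Then
  $v^H_\alpha=x_0$, where
  \begin{align}\label{eq:x}
    x_d:=B,\qquad x_{t-1}:=U_t^\dagger P_t\,x_t\,Q_tU_t.
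  \end{align}
  Each $x_t$ is unitary and depends only on the layers after $t$. In
  particular, the diagonal entries of $\Gamma$ equal $1$.

  Let $\alpha'\neq\alpha$ and mark the corresponding objects by a prime.
  Distinct directions in one layer have distinct Pauli strings. Hence
  there is a smallest $t$ with $(P_t,Q_t)\neq(P_t',Q_t')$, and
  $t\in\mathcal T$. In the earlier layers, \eqref{eq:x} applies the same
  isometries of $\mathcal H$ for $\alpha$ and $\alpha'$, so that
  $$\langle v^H_{\alpha'},v^H_\alpha\rangle
    =\langle P_t'x_t'Q_t',\,P_tx_tQ_t\rangle.$$
  Let $W:=U_{t+s}\cdots U_{t+1}$. Nothing is inserted in the layers
  $t+1,\dots,t+s-1$. Therefore $x_t=W^\dagger yW$ and $x_t'=W^\dagger
  y'W$, where the unitaries $y:=P_{t+s}x_{t+s}Q_{t+s}$ and $y'$ are
  jointly independent of $W$.

  Layer $t$ belongs to a single block, so either $Q_t=Q_t'=I$ or
  $P_t=P_t'=I$. Correspondingly, $P_t'P_t$ or $Q_tQ_t'$ is a phase times
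  a Pauli string $P\neq I$, and
  $$|\langle v^H_{\alpha'},v^H_\alpha\rangle|=|\tau(WPW^\dagger A)|
    \qquad\text{with }A=yy'^\dagger\text{ or }A=y'^\dagger y.$$
  By Remark \ref{R1}.1, every off-diagonal entry of $\Gamma$ has second
  moment at most $N^{-2K}$. There are at most $N^{2K}$ such entries. The
  off-diagonal part of $\Gamma$ thus has expected Frobenius norm at most
  $1$, which proves \eqref{eq:gram}.

  By \eqref{eq:gram} and the Cauchy--Schwarz inequality,
  $$\E\Big\|\sum_\alpha\partial_\alpha\psi\;v^H_\alpha\Big\|_\tau
    \leq\E\Big[\|\Gamma\|^{1/2}
    \Big(\sum_\alpha|\partial_\alpha\psi|^2\Big)^{1/2}\Big]
    \leq\sqrt2\,\|\nabla_J\psi\|_2.$$
  Summing over the $2^{|J|}$ sets $H$ in \eqref{eq:leibniz} gives
  \eqref{eq:adm}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:state}]
  The number of terms is at most $4(3n)^r\leq4N^r$. Let $V:=(bM)^{2k}$.
  The difference in \eqref{eq:state} is $\sum_pR_p(V)$, where $p$ runs
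  over $I,X,Y,Z$ and
  $$R_p(V):=\sum_{P:\,P_1=p,\ |\sigma(P)|>r}\tr(\rho P)\,\tau(PV).$$
  In this proof $P_1$ denotes the letter of $P$ at qubit $1$.

  Let $u$ be a product of independent Haar distributed elements of
  $SU(2)$ on the qubits $2,\dots,n$. Each factor can be absorbed into the
  first gate on its qubit, so $Uu$ has the law of $U$. Since $u$ commutes
  with $M$, the matrix $u^\dagger Vu$ has the law of $V$.

  Now fix $V$, and let $m(p,\sigma)$ be the sum of $|\tau(QV)|^2$ over
  the strings with $Q_1=p$ and $\sigma(Q)=\sigma$. These numbers add up
  to $1$. Conjugation by $u$ rotates $(X,Y,Z)$ uniformly and
  independently at each qubit other than $1$. For fixed $p$, the
  variables $\tau(Pu^\dagger Vu)$ with $P_1=p$ are therefore orthogonal,
  with second moments $3^{-|\sigma(P)|}m(p,\sigma(P))$. Moreover, the sum
  of $\tr(\rho P)^2$ over all strings supported in $\sigma\cup\{1\}$ is
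  $2^{|\sigma|+1}$ times the purity of a reduced state of $\rho$, and so
  at most $2^{|\sigma|+1}$. Hence
  $$\E_u\Big|\sum_pR_p(u^\dagger Vu)\Big|^2
    \leq4\sum_p\sum_{|\sigma|>r}2\,(2/3)^{|\sigma|}m(p,\sigma)
    \leq8\,(2/3)^r.$$
  Averaging over $V$ gives \eqref{eq:state}.
\end{proof}

\section{Proof of Theorem \ref{T1}}
\label{S:T1}
In Steps 1--3, $F=\langle b,\chi b\rangle$ and $K$ are as in part 1 of
the theorem. Step 1 removes the need to choose the blocks in advance.
Step 2 bounds the number of gates that a set $S$ of appreciable mass has
in one layer, and Step 3 bounds the number of layers it meets.

\subsection{Step 1: Random blocks}
\begin{proposition}\label{P2}
  Suppose we are given disjoint sets of gates, called cells, such that
  any $K$ disjoint unions of cells are admissible. Then
  $$\mu_F\{S:S\text{ meets at least }4\lambda K\text{ cells}\}
    \leq2^{1-K}.$$
\end{proposition}

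\begin{proof}
  Assign the cells independently and uniformly to $2K$ blocks. Fix a set
  $S$ in the family $\mathcal S$ of the statement. In a given block, the
  number of cells that meet $S$ is binomial with some mean
  $m\geq2\lambda$ and variance at most $m$. By Chebyshev's inequality it
  is smaller than $\lambda$ with probability at most $4/m\leq\frac14$.
  The expected number of blocks with fewer than $\lambda$ elements of $S$
  is thus at most $K/2$. So, with probability at least $\frac12$, there
  are $K$ blocks which each contain at least $\lambda$ elements of $S$.

  For every assignment, Lemma \ref{L:parts} applies to each choice of $K$
  blocks. Averaging over the assignment, we find
  $\frac12\mu_F(\mathcal S)\leq\binom{2K}K8^{-K}\leq2^{-K}$.
\end{proof}

\subsection{Step 2: Few gates in each layer}
Take as cells the single gates of one layer. By Lemma \ref{L:layer},
Proposition \ref{P2} applies. Summing over the layers gives
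\begin{align}\label{eq:step2}
  \mu_F\{S:S\text{ has at least }4\lambda K\text{ gates in some layer}\}
  \leq d\,2^{1-K}.
\end{align}

\subsection{Step 3: Few layers}
Let $s:=s_K$ and split $\{1,\dots,d-s\}$ into residue classes modulo $s$.
At most $\min(s,d)$ classes are non-empty. For one such class, take its
layers as cells. By Lemma \ref{L:time}, Proposition \ref{P2} applies
again. At most $s$ layers lie in no class. A set that meets more than
$(4\lambda K+1)s$ layers must therefore meet at least $4\lambda K$ layers
of some class, and
\begin{align}\label{eq:step3}
  \mu_F\{S:S\text{ meets more than }(4\lambda K+1)s\text{ layers}\}
  \leq d\,2^{1-K}.
\end{align}

\subsection{Conclusion}
A set $S$ that belongs to neither of the families in \eqref{eq:step2} and
\eqref{eq:step3} satisfies
$$|S|\leq4\lambda K(4\lambda K+1)s_K\leq CwK^3\log N.$$
This proves \eqref{eq:T1a}.

We turn to part 2. At infinite temperature, take $\chi(A):=MAM$ and
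$K:=\lceil\log(4d/\varepsilon^2)\rceil=\sO(\ell)$ in part 1. For a
general state let $r:=\lceil4\log(6/\varepsilon)\rceil$. By Lemma
\ref{L:state}, the function
$$\widetilde F:=\tau(\rho_r\,bMbM)=\langle b,MbM\rho_r\rangle$$
satisfies $\|F^{(1)}_\rho-\widetilde F\|_2\leq\varepsilon/2$, and the map
$A\mapsto MAM\rho_r$ has norm at most $4N^r$. Apply part 1 to $\widetilde
F/(4N^r)$ with
$$K:=\big\lceil\log(256\,dN^{2r}/\varepsilon^2)\big\rceil=\sO(\ell^2).$$
Its hypotheses hold under the conditions in \eqref{eq:T1b}, and it gives
$\|\widetilde F-\widetilde F^{\leq D}\|_2\leq\varepsilon/2$. Since
$F\mapsto F-F^{\leq D}$ is an orthogonal projection, \eqref{eq:T1b}
follows.\qed

\section{Proof of Theorem \ref{T3}}
\label{S:higher}

\subsection{First derivatives}
Let $F$ be as in part 1. By \eqref{eq:gap},
\begin{align}\label{eq:infl}
  \sum_S|S|\,\|F_S\|_2^2\leq\sum_a\E\big[\overline F\Delta_aF\big]
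  =\E\sum_\alpha|\partial_\alpha F|^2,
\end{align}
where $\alpha$ runs over all directions. The product rule and the
cyclicity of $\tau$ give $\partial_\alpha F=\langle A',\partial_\alpha
b\rangle$ for a random matrix $A'$ which does not depend on $\alpha$ and
has $\|A'\|_\tau\leq2k$.

Let $s:=s_1$. Partition the gates into at most $2s$ sets: one for each
residue class of $\{1,\dots,d-s\}$ modulo $s$, and one for each remaining
layer. Regard any one of these sets as a single block, so that
$\partial_\alpha b=i(v_\alpha^\emptyset-v_\alpha^{\{1\}})$ by
\eqref{eq:leibniz}. For both choices of $H$, the Gram matrix of the
$v^H_\alpha$ in this block satisfies $\E\|\Gamma\|\leq2$. For a residue
class this is Lemma \ref{L:time}. For a single layer $\Gamma$ is the
identity, since distinct Pauli strings are orthogonal. As
$$\sum_\alpha|\langle A',v^H_\alpha\rangle|^2
  \leq\|\Gamma\|\,\|A'\|_\tau^2\leq4k^2\|\Gamma\|,$$
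each set contributes at most $32k^2$ to \eqref{eq:infl}. The total is at
most $64k^2s_1$, which proves \eqref{eq:T3}. The bound on $\|F-F^{\leq
  D}\|_2$ follows by Markov's inequality.

\subsection{General states on a grid}
Let $V:=(bM)^{2k}$ and put
$$r:=\lceil4\log(9/\varepsilon)\rceil,\qquad
  K:=r+\lceil\log(12/\varepsilon)\rceil,\qquad s:=s_K.$$
We take $c\geq2K$, so that $n\geq2K\log N$. By Lemma \ref{L:state},
replacing $F^{(k)}_\rho$ by $\tau(\rho_rV)$ costs at most $\varepsilon/3$
in $L^2$. Call a string $P$ with $|\sigma(P)|\leq r$ \emph{remote} if its
support contains a qubit at graph distance more than $2sr$ from qubit
$1$. We claim that
\begin{align}\label{eq:remote}
  \|\tau(PV)\|_2\leq N^{-K}\qquad\text{for every remote }P.
\end{align}

Among the $r$ ranges $(2sj,2s(j+1)]$, $0\leq j<r$, of distances from
qubit $1$, at least one contains no qubit of $\sigma(P)$. Hence
$P=P'P''$, where $P'\neq I$ and $\supp P'$ is at distance more than $2s$
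from $\supp P''\cup\{1\}$. Let $t:=\min(s,d)$ and $W:=U_t\cdots U_1$.
With $B_t$ as in the proof of Lemma \ref{L:layer},
$$\tau(PV)=\tau(WP'W^\dagger A''),\qquad
  A'':=WP''W^\dagger\,\big(B_t\,WMW^\dagger\big)^{2k}.$$
The matrix $WP'W^\dagger$ involves only qubits and gates within distance
$t$ of $\supp P'$. Likewise, $WP''W^\dagger$ and $WMW^\dagger$ involve
only those within distance $t$ of $\supp P''\cup\{1\}$. These two regions
are disjoint, so the unitary $A''$ is independent of $WP'W^\dagger$. If
$t=s$, then \eqref{eq:remote} follows from Remark \ref{R1}.1. If $t=d<s$,
then $B_t=B$ is a Pauli string occurring an even number of times, so
$A''$ acts trivially outside the second region. The trace then factorizes
and vanishes, since $\tau(P')=0$. This proves the claim.

By \eqref{eq:remote}, deleting the remote strings from $\rho_r$ costs at
most $4N^{r-K}\leq\varepsilon/3$. A ball of radius $2sr$ contains at most
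$(4sr+1)^\nu$ qubits, so the matrix $A$ that remains satisfies
$$\|A\|\leq4\big(3(4sr+1)^\nu\big)^r.$$
For fixed $k,\nu,\varepsilon$ this is at most a fixed power of $\log N$.
By part 1, truncating $\tau(AV)$ at any degree $D\geq
9Ck^2w\|A\|^2\varepsilon^{-2}\log N$ costs at most another
$\varepsilon/3$. Since $F\mapsto F-F^{\leq D}$ is an orthogonal
projection, part 2 follows for $c$ large enough.\qed

\end{document}
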